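\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Ot}{\widetilde O}
\newcommand{\eps}{\varepsilon}
\newcommand{\En}{\mathcal E}
\newcommand{\Cy}{\mathcal C}
\newcommand{\Reff}{\mathcal R_{\mathrm{eff}}}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\osc}{osc}

\title{Fast-Forwarding Directed Random Walks\\ in Near-Linear Space and Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show how to sample the position of a random walk after $T$ steps, on an arbitrary directed graph given as a stream, with $n\log^{O(1)}(nT)$ memory and $O(\log T\log(nT))$ passes, up to any constant total variation error. The length $T$ may be far larger than the memory. This answers a question of Panigrahy and improves on the $\Ot(\sqrt T)$ passes of Das Sarma, Gollapudi, and Panigrahy (PODS 2008). For every polynomial $T$, the same method evaluates $P^Tf$ to additive error $\eps$ in each coordinate in time $m^{1+o(1)}\eps^{-O(1)}$, where $P$ is any transition matrix with $m$ nonzero entries and $f$ is bounded. Both results follow from a sparsification theorem for Markov chains whose error does not scale with the stationary probability of the starting vertex.
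\end{abstract}

\section{Introduction}

A basic question about a Markov chain is where it will be after $T$ steps. A directed graph with $n$ vertices, $m$ edges, and weights $w$ defines the chain $X_0,X_1,\dots$ with transition matrix
\[
P(u,v)=\frac{w(u,v)}{\sum_{v'}w(u,v')}.
\]
Given $X_0=s$, we would like to sample $X_T$, or to estimate $(P^Tf)(s)=\E f(X_T)$, at a cost that barely depends on $T$.

These tasks arise in ranking web pages, in the transient analysis of stochastic systems, and in evaluating a policy over a finite horizon. For a geometrically distributed number of steps they reduce to one linear system, for which fast solvers exist \cite{CKPPSV,CKPPRSV}. A fixed number of steps is more delicate. A directed walk can carry periodic information for a long time, and eigenvalues anywhere near the unit circle affect the answer.

In the streaming model, the algorithm reads the edges in an arbitrary order, possibly several times. It is called \emph{semi-streaming} if its memory is nearly linear in $n$. Das Sarma, Gollapudi, and Panigrahy \cite{DGP} sampled $X_T$ in this model with $\Ot(\sqrt T)$ passes. Panigrahy \cite{Pan} asked whether a number of passes polylogarithmic in $n$ and $T$ is enough. He also asked about approximating the law of $X_T$ and finding its most likely values. Chen, Kol, Paramonov, Saxena, Song, and Yu \cite{CKPSSY} later proved lower bounds for producing the entire trajectory, and asked what changes when only the last vertex is required.

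Recently, Anari and Haqi \cite{AH} gave a polylogarithmic-round distributed algorithm for a different task, sampling a random spanning tree. They overestimate edge marginals by effective resistances, split edges into parallel copies, gather $\Ot(n)$ random copies in one place, and sample inside the gathered graph. Like them, we sample inside a sparse random graph, in our case to obtain the endpoint of a directed walk. The quantities to overestimate are again spanning tree marginals, taken in an auxiliary bipartite graph.

\subsection{Our Contribution}

Input weights are positive integers bounded by $U$, and every vertex has an outgoing edge. For an error parameter $\eps\in(0,1)$, set $N=2nmUT/\eps$. The notation $\Ot(\cdot)$ hides powers of $\log N$. \emph{With high probability} means with probability at least $1-N^{-c}$, for a constant $c$ of our choice.

\begin{theorem}[\textbf{Main Result}]\label{thm:main}
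There is a streaming algorithm that, given a weighted directed graph $G$, makes $O(\log(2T)\log N)$ passes, uses $\Ot(n/\eps^2)$ bits of memory, and outputs a random reweighted subgraph of $G$. Its transition matrix $\widehat P$ has the following property. For every fixed $s\in V$, $t\le T$, and $f\colon V\to[-1,1]$, with high probability
\[
\bigl|(\widehat P^tf)(s)-(P^tf)(s)\bigr|\le\eps .
\]
Moreover:
\begin{enumerate}
\item The endpoint of a $t$-step walk from $s$ on the output graph has law within total variation distance $\eps$ of $P^t(s,\cdot)$. This law includes the randomness of the output graph.
\item With high probability, $|\widehat P^t(s,v)-P^t(s,v)|\le\eps$ for all $s,v\in V$ and all $t\le T$.
\end{enumerate}
If $G$ is Eulerian, one pass suffices.
\end{theorem}

No assumption is made on connectivity, mixing time, or the stationary distribution. The second item also identifies the most likely endpoints, up to additive error $\eps$.

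The algorithm does not need to know $s$ or $t$ while it reads the stream. For entire trajectories, algorithms that are oblivious to $s$ need $\widetilde\Omega(n\sqrt T)$ space when $\log^{40}n\le T\le n$, however many passes they make \cite{CKPSSY}. Theorem~\ref{thm:main} shows that this barrier does not apply to endpoints.

Combining the same sparsification with repeated squaring gives a sequential algorithm.

\begin{theorem}\label{thm:time}
Suppose that $N=n^{O(1)}$. In time $m^{1+o(1)}\eps^{-2}+n^{1+o(1)}\eps^{-6}$ one can do either of the following:
\begin{enumerate}
\item Given $f\colon V\to[-1,1]$, compute a vector that with high probability is within $\eps$ of $P^Tf$ in every coordinate.
\item Given $s$, sample a vertex whose law is within total variation distance $\eps$ of $P^T(s,\cdot)$.
\end{enumerate}
\end{theorem}

The earlier methods we know for general chains are direct simulation, which takes $T$ steps per sample, matrix--vector iteration, which takes $O(mT)$ time, and dense squaring, which takes $\Ot(n^\omega)$ time.

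Our results concern the endpoint and do not produce the trajectory. Their dependence on $1/\eps$ is polynomial. For the second item of Theorem~\ref{thm:main} this cannot be avoided (Remark~\ref{rem:eps}). We do not know whether it can be avoided for sampling.

\subsection{Related Work}

Most streaming work on random walks concerns trajectories. Jin \cite{Jin} showed that the one-pass space complexity is $\widetilde\Theta(nT)$ for directed graphs and $\widetilde\Theta(n\sqrt T)$ for undirected graphs. Chen et al.\ \cite{CKPSSY} showed that it is $\widetilde\Theta(n\sqrt T)$ for directed graphs with two passes. Better bounds are known for graphs of large minimum degree \cite{EKSZ} and for short walks in randomly ordered streams \cite{KKP}.

The closest work on sparsification is on unit-circle and singular value approximation \cite{AKMPSV,APPSV}. These notions control all powers of an Eulerian walk matrix, but in $L^2(\pi)$, where $\pi$ is the stationary distribution. They bound the error in $(P^tf)(s)$ by $O(\eps)\|f\|_{L^2(\pi)}/\sqrt{\pi(s)}$. Even in a regular graph, this is of order $\eps\sqrt n$ when $f$ indicates half of the vertices.

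No fixed sparse graph can give a total variation guarantee, as one step on the complete graph shows. One has to average over the sparse graph. Anari, Liu, and Vuong \cite{ALV} found a similar phenomenon for spanning trees: random subgraphs with $\Ot(n)$ edges are poor proxies for counting but good ones for sampling. Their theorem underlies \cite{AH}. Those papers resample repeatedly along a Markov chain that has the target distribution as its stationary law. We have no such chain for endpoints, so we bound the bias of one random sparse graph directly.

The operations in our sparsifier are known. Toggling short cycles is due to Chu, Gao, Peng, Sachdeva, Sawlani, and Wang \cite{CGPSSW}. Certifying small resistances by a bundle of spanners is due to Koutis and Xu \cite{KX}. The gradual rescaling in Lemma~\ref{lem:scale} follows \cite{CKPPSV,AJSS}. What is new is the guarantee for a single starting vertex and a bounded test function. Its proof interpolates by stochastic localization \cite{Eldan}. It charges errors to a budget that does not grow with $T$, in the spirit of the weight lemma for regular branching programs \cite{BRRY}.

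\section{Preliminaries}

For a weighted directed multigraph, let $W$ be the weighted adjacency matrix, and let $d$ and $d'$ be the weighted out- and in-degrees. Thus $P=D^{-1}W$ with $D=\operatorname{diag}(d)$. We write $\mu(h)=\sum_v\mu(v)h(v)$. Throughout, $\Lambda$ is a sufficiently large constant multiple of $\log N$.

\subsection{Balanced Graphs}

Multiplying the weights of all edges that leave a vertex by the same number does not change $P$. We use this freedom to reach the following normal form.

\begin{definition}
A graph is \emph{$T$-balanced} if $d'(v)\le e^{4/T}d(v)$ for all $v$, and
\[
4+\ln\frac{\sum_v d(v)}{\min_v d(v)}\le\Lambda .
\]
\end{definition}

This property depends only on the degrees. An Eulerian input graph already has it.

\subsection{The Bipartite Lift and Effective Resistance}

The \emph{lift} of $G$ is the undirected bipartite graph with a \emph{tail} $u^+$ and a \emph{head} $u^-$ for each $u\in V$. Each edge $e=(u,v)$ of $G$ becomes an edge $u^+v^-$ of weight $w_e$. The energy of a function $z$ on the lift is
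\[
\En(z)=\sum_{e=(u,v)}w_e\bigl(z(u^+)-z(v^-)\bigr)^2 .
\]

\begin{fact}[see \cite{LP}]\label{fact:res}
Effective resistance satisfies the triangle inequality and does not increase when edges are added. For all vertices $a,b$ in the same component and all $z$,
\[
(z(a)-z(b))^2\le\Reff(a,b)\,\En(z).
\]
An edge $e$ belongs to the weighted random spanning tree of its component with probability $w_e\Reff(e)$.
\end{fact}

\subsection{Cycle Toggling}

\begin{definition}\label{def:light}
Let $\Cy$ be a collection of edge-disjoint simple cycles in the lift, with a number $w_c>0$ for each $c\in\Cy$. It is \emph{$(\ell,\tau)$-light} if, for each $c\in\Cy$:
\begin{itemize}
\item $c$ has at most $\ell$ edges, each of weight at least $w_c$; and
\item $w_c\Reff(a,b)\le\tau$ for all vertices $a,b$ of $c$, where the resistance is computed after deleting the edges of all cycles in $\Cy$.
\end{itemize}
\end{definition}

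Give the edges of a cycle $c$ alternating signs. Let $\Delta_c\in\R^{V\times V}$ be the adjacency matrix of these edges with weights $\pm w_c$. All row and column sums of $\Delta_c$ are zero.

Suppose that every edge of $c$ has weight exactly $w_c$. To \emph{toggle} $c$ is to add $\Delta_c$ or $-\Delta_c$ to $W$, according to a fair coin. This deletes half of the edges of $c$, doubles the others, and preserves $d$ and $d'$.

\begin{fact}[\cite{Tropp}]\label{fact:tropp}
Let $M_c$ be $n\times n$ matrices with $\|\sum M_cM_c^\top\|\le v$ and $\|\sum M_c^\top M_c\|\le v$. For independent uniform signs $\xi_c$,
\[
\Pr\Bigl[\bigl\|\textstyle\sum\xi_cM_c\bigr\|\ge a\Bigr]\le 2n\,e^{-a^2/(2v)}.
\]
\end{fact}

The following algorithms are needed only for Theorem~\ref{thm:time}.

\begin{fact}\label{fact:fast}
For graphs with $n$ vertices and $m\ge n$ edges, the following can be done with high probability.
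\begin{enumerate}
\item In an unweighted undirected graph, find a spanner with $\Ot(n)$ edges and stretch $O(\log n)$, in time $\Ot(m)$ \cite{BS}.
\item In an unweighted undirected graph, partition all but $n^{1+o(1)}$ edges into cycles of length $n^{o(1)}$, in time $m^{1+o(1)}$ \cite{CGPSSW}.
\item In a directed graph with polynomially bounded weights, compute PageRank with inverse polynomial restart probability to inverse polynomial error, in time $m^{1+o(1)}$ \cite{CKPPRSV}.
\end{enumerate}
\end{fact}

\section{Endpoint Sampling Algorithm}

The algorithm has four components:
\begin{enumerate}
\item Rescale the graph so that it is $T$-balanced (Lemma~\ref{lem:scale}).
\item Split each edge into parallel copies whose weights are powers of two.
\item Store enough copies to certify that all the others have small spanning tree marginals in the lift. Thin the others by toggling (Algorithm~\ref{alg:sparsify}).
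\item Run the walk on the stored graph.
\end{enumerate}

We begin with the reason that spanning tree marginals are relevant. Fix a starting vertex $s$ and let $\mu_i$ be the law of $X_i$. Define a function $x_i$ on the lift by
\begin{equation}\label{eq:x}
x_i(u^+)=\sqrt{\frac{\mu_i(u)}{d(u)}},\qquad x_i(v^-)=\sqrt{\frac{\mu_{i+1}(v)}{d'(v)}} .
\end{equation}
Heads with $d'(v)=0$ are isolated, and we ignore them.

\begin{lemma}\label{lem:energy}
If $G$ is $T$-balanced, then $\sum_{i<T}\En(x_i)\le\Lambda$.
\end{lemma}

\begin{proof}
Let $H_i=\sum_u\mu_i(u)\ln(\mu_i(u)/d(u))$. We use the inequality
\[
(\sqrt a-\sqrt b)^2\le a\ln(a/b)-a+b
\]
on each edge $e=(u,v)$, with $a=x_i(u^+)^2$ and $b=x_i(v^-)^2$. The number $w_ea$ is the probability that step $i+1$ uses $e$. The numbers $w_ea$ sum to one, and so do the numbers $w_eb$. Hence
\[
\En(x_i)\le H_i-\sum_v\mu_{i+1}(v)\ln\frac{\mu_{i+1}(v)}{d'(v)}\le H_i-H_{i+1}+\frac4T .
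\]
Sum over $i<T$. We have $H_0=-\ln d(s)$, and $H_T\ge-\ln\sum_vd(v)$ by Jensen's inequality.
\end{proof}

By Fact~\ref{fact:res}, the contribution of one edge to $\sum_i\En(x_i)$ is at most $\Lambda$ times its spanning tree marginal. This overestimate holds for every starting vertex and covers the whole duration of the walk.

\begin{algorithm}[ht]
\caption{One-pass sparsification}\label{alg:sparsify}
\KwIn{A stream of edges with integer weights, and an integer $k$}
\KwOut{A reweighted subgraph $\widehat G$}
$\ell\gets2\lceil\log_2(2n)\rceil+2$\;
For each level $j\ge0$, let $H_{j,1},\dots,H_{j,k+1}$ be empty multigraphs on the vertices of the lift\;
\For{each edge $e$, and each $2^j$ in the binary expansion of $w_e$}{
  \textsc{Insert}$(e,j)$\;
}
\Return{all stored copies, where a copy at level $j$ has weight $2^j$}\;
\BlankLine
\textbf{procedure} \textsc{Insert}$(e,j)$:\\
\eIf{$H_{j,i}+e$ has no cycle of length at most $\ell$ for some $i$}{
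  Add $e$ to the first such $H_{j,i}$\;
}{
  Find a cycle $c$ of length at most $\ell$ in $H_{j,k+1}+e$, and remove its edges from $H_{j,k+1}$\;
  Choose one of the two alternating halves of $c$ by a fair coin\;
  Call \textsc{Insert}$(e',j+1)$ for each $e'$ in that half\;
}
\end{algorithm}

In the next statement, a vector in $\R^V$ is regarded as a function on the lift that takes equal values at $u^+$ and $u^-$.

\begin{theorem}\label{thm:sparsify}
Let $G$ have integer weights of total $N^{O(1)}$. Run Algorithm~\ref{alg:sparsify} with $k=\lceil C\ell^7\Lambda^7/\eps^2\rceil$, for a large constant $C$. The algorithm stores $O(nk\Lambda)$ edges, and $\widehat G$ has the same in- and out-degrees as $G$. Furthermore:
\begin{enumerate}
\item[(a)] If $G$ is $T$-balanced, then for fixed $s$, $t\le T$, and $f\colon V\to[-1,1]$, with high probability $|(\widehat P^tf)(s)-(P^tf)(s)|\le\eps$.
\item[(b)] With high probability, $|x^\top(W-\widehat W)y|\le\frac18\sqrt{\En(x)\En(y)}$ for all $x,y\in\R^V$.
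\end{enumerate}
\end{theorem}

\begin{proof}
Toggling preserves degrees, so only $O(\Lambda)$ levels are used. A graph with $2n$ vertices and more than $4n$ edges has a subgraph of minimum degree three, and hence a cycle of length at most $\ell$. Each $H_{j,i}$ therefore has at most $4n$ edges.

We reveal the coins level by level. Let $G_j$ be the graph obtained from the input by performing only the toggles at levels below $j$. The sequence of arrivals at level $j$ is determined by the input and the coins of lower levels. So is the collection $\Cy_j$ of cycles found at level $j$. Given those coins, $G_{j+1}$ is obtained from $G_j$ by toggling the cycles of $\Cy_j$ independently.

Each edge of a cycle in $\Cy_j$ was rejected by $H_{j,1},\dots,H_{j,k}$. Its endpoints are thus joined by a path of length less than $\ell$ in each of these graphs. The graphs are edge-disjoint and their edges are never toggled, so they certify resistance at most $\ell/(k2^j)$ between the endpoints. By the triangle inequality, $\Cy_j$ is $(\ell,\tau)$-light in $G_j$, with $w_c=2^j$ and $\tau=\ell^2/k$.

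By Proposition~\ref{prop:toggle} below, each level changes $(P^tf)(s)$ by $O(\eps/(\sqrt C\Lambda))$ with high probability. Summing over the levels proves (a).

Part (b) is the argument of \cite{CGPSSW}. Consider one level. Let $\En(x)=x^\top Lx$ be the energy in $G_j$, and let $\En_c$ be the part contributed by $c$. Write $\osc_c$ for the maximum minus the minimum over the vertices of $c$. Since $\Delta_c$ has zero row and column sums,
\[
|x^\top\Delta_cy|\le\ell w_c\osc_c(x)\osc_c(y)\le\ell\sqrt{\ell\,\En_c(x)}\sqrt{\tau\,\En(y)} .
\]
The same bound holds with $\En_c(x)\En(y)$ replaced by $\En(x)\En_c(y)$. Fact~\ref{fact:tropp} therefore applies to $M_c=L^{\dagger/2}\Delta_cL^{\dagger/2}$ with $v=\tau\ell^3$. With high probability the level changes $x^\top Wy$ by at most $\beta\sqrt{\En(x)\En(y)}$ for all $x,y$, where $\beta=O(\sqrt{\tau\ell^3\Lambda})$. Since degrees are preserved, it changes $\En(x)$ by a factor $1\pm2\beta$. Summing over the levels proves (b).
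\end{proof}

\begin{proposition}\label{prop:toggle}
Let $G$ be $T$-balanced. Let $\Cy$ be an $(\ell,\tau)$-light collection of $N^{O(1)}$ cycles, where $4\tau\ell\Lambda\le1$ and each edge of $c$ has weight exactly $w_c$. Fix $s$, $t\le T$, $f\colon V\to[-1,1]$, and a constant $c_0$. With high probability, toggling all cycles independently changes $F=(P^tf)(s)$ by at most
\[
O\bigl(\sqrt{\tau\ell^5\Lambda^5}\bigr)+N^{-c_0}.
\]
\end{proposition}

\begin{proof}
We reveal the coins gradually. Take independent Brownian motions $B_c$, and let
\[
d\theta_c=(1-\theta_c^2)\,dB_c,\qquad\theta_c(0)=0 .
\]
Each $\theta_c$ is a martingale in $(-1,1)$. It\^o's formula gives $\E\sqrt{1-\theta_c(r)^2}=e^{-r/2}$. Hence the limits $\theta_c(\infty)$ are independent uniform signs, and
\begin{equation}\label{eq:tail}
\E|\theta_c(\infty)-\theta_c(r)|=\E[1-\theta_c(r)^2]\le e^{-r/2}.
\end{equation}
The matrix $W(r)=W+\sum_c\theta_c(r)\Delta_c$ interpolates between $G$ and the toggled graph. It has the same degrees as $G$ at all times.

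At time $r$, the edges of $c$ have weights $w_c(1\pm\theta_c)\ge\widetilde w_c$, where $\widetilde w_c=w_c(1-\theta_c^2)/2$. So $\Cy$ is $(\ell,\tau)$-light in $W(r)$ with the numbers $\widetilde w_c$. Let $\partial_c$ denote the derivative in the direction $(\widetilde w_c/w_c)\Delta_c$. Then
\[
dF=2\sum_c\partial_cF\,dB_c+2\sum_c\partial_c^2F\,dr .
\]
Apply Lemma~\ref{lem:deriv} below, up to a time $R=\Theta(\Lambda)$. The total drift is at most $46R\sqrt{\tau\ell^5\Lambda^3}$. The martingale part has quadratic variation at most $16R\tau\ell\Lambda$, so it is $O(\sqrt{\tau\ell\Lambda^3})$ with high probability.

After time $R$, each row of $P$ moves by at most $\max_c|\theta_c(\infty)-\theta_c(R)|$ in $\ell_1$ norm. The value $F$ moves by at most $T$ times this amount. By \eqref{eq:tail} and Markov's inequality, that is at most $N^{-c_0}$ with high probability.
\end{proof}

The following lemma is the main step. Its first bound controls the fluctuations of the sparsifier. Its second controls the bias that arises when the walk meets the same cycle more than once.

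\begin{lemma}\label{lem:deriv}
Let $G$ be $T$-balanced, and let $\Cy$ be $(\ell,\tau)$-light with $\sigma^2:=4\tau\ell\Lambda\le1$. Let $F=(P^tf)(s)$, where $t\le T$ and $\|f\|_\infty\le1$. Let $\partial_c$ denote the derivative with respect to $W$ in the direction $\Delta_c$. Then
\[
\sum_{c}(\partial_cF)^2\le\sigma^2,\qquad\sum_c|\partial_c^2F|\le23\sqrt{\tau\ell^5\Lambda^3}.
\]
\end{lemma}

\begin{proof}
Sums over $i$ run from $0$ to $t-1$. Let $x_i$ be as in \eqref{eq:x}, and put
\[
g_i(u)=x_i(u^+)^2,\qquad f_i=P^{t-i}f,\qquad\dot f^{\,c}_i=\partial_cf_i .
\]
The direction $\Delta_c$ leaves $D$ unchanged, so $P$ is affine along it. The product rule gives
\begin{equation}\label{eq:derivs}
\partial_cF=\sum_ig_i^\top\Delta_cf_{i+1},\qquad\partial_c^2F=2\sum_ig_i^\top\Delta_c\dot f^{\,c}_{i+1}.
\end{equation}

\emph{Step 1: the contribution of one cycle.}
Define $a_c=w_c\sum_i\osc_c(x_i)^2$. Lemma~\ref{lem:energy} bounds this in two ways:
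\begin{equation}\label{eq:a}
a_c\le\tau\Lambda,\qquad\sum_ca_c\le\ell\Lambda .
\end{equation}
The first uses Fact~\ref{fact:res}. The second uses Cauchy--Schwarz along each cycle and the edge-disjointness of the cycles.

Let $u^+$ be a tail of $c$, with positive edge $(u,v)$ and negative edge $(u,v')$. Write $\delta_uh=h(v)-h(v')$, so that $(\Delta_ch)(u)=w_c\delta_uh$. Sums over $u$ below run over the tails of $c$. For a sequence $h=(h_i)$ of functions on $V$, define
\[
J_c(h)=w_c\sum_i\Bigl(\sum_ux_i(u^+)\,|\delta_uh_{i+1}|\Bigr)^2 .
\]
Since $\sum_u\delta_uh_{i+1}=0$, we may subtract from $g_i$ its minimum over the tails of $c$ without changing $g_i^\top\Delta_ch_{i+1}$. What remains at $u$ lies between $0$ and $2x_i(u^+)\osc_c(x_i)$. Cauchy--Schwarz in $i$ yields
\begin{equation}\label{eq:basic}
\sum_i|g_i^\top\Delta_ch_{i+1}|\le2\sqrt{a_cJ_c(h)} .
\end{equation}

\emph{Step 2: first derivatives.}
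For $h\colon V\to\R$, let $\bar h$ be the function on the lift that equals $Ph$ on tails and $h$ on heads. Define a weighted energy by
\[
\En_i(z)=\sum_{e=(u,v)}w_e\,x_i(u^+)^2\bigl(z(u^+)-z(v^-)\bigr)^2 .
\]
Then $\En_i(\bar h)$ is the expected conditional variance of $h(X_{i+1})$ given $X_i$. That is,
\begin{equation}\label{eq:var}
\En_i(\bar h)=\mu_{i+1}(h^2)-\mu_i\bigl((Ph)^2\bigr).
\end{equation}
Let $b_c=J_c((f_i))$. Bound $|\delta_uf_{i+1}|$ by the sum of the absolute increments of $\bar f_{i+1}$ along the two edges of $c$ at $u^+$. Cauchy--Schwarz and edge-disjointness give
\begin{equation}\label{eq:b}
\sum_cb_c\le\ell\sum_i\En_i(\bar f_{i+1})\le\ell ,
\end{equation}
because \eqref{eq:var} telescopes when $Pf_{i+1}=f_i$. Now \eqref{eq:derivs}, \eqref{eq:a}, and \eqref{eq:basic} imply
\[
\sum_c(\partial_cF)^2\le4\sum_ca_cb_c\le\sigma^2 .
\]

This proves the first claim, for every starting vertex and every length up to $T$. Consequently $\sum_c\dot f^{\,c}_i(v)^2\le\sigma^2$ for all $i$ and $v$. Let $z_i^c$ be the function $\bar h$ for $h=\dot f^{\,c}_{i+1}$. By Jensen's inequality at the tails,
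\begin{equation}\label{eq:point}
\sum_cz_i^c(a)^2\le\sigma^2\qquad\text{at every vertex $a$ of the lift.}
\end{equation}

\emph{Step 3: the energy of the derivatives.}
Let $\hat x_{i,c}$ be the maximum of $x_i$ over the vertices of $c$. Define
\[
Q_c=\sum_i\En_i(z_i^c),\qquad Z_c=w_c\sum_i\hat x_{i,c}^2\,\osc_c(z^c_i)^2,
\]
and let $Q=\sum_cQ_c$ and $Z=\sum_cZ_c$. We bound each of $Q$ and $Z$ in terms of the other.

Fix $c$. We have $\dot f^{\,c}_t=0$ and
\[
\dot f^{\,c}_i=P\dot f^{\,c}_{i+1}+\rho_i,\qquad\text{where }\rho_i=D^{-1}\Delta_cf_{i+1}.
\]
Substitute this into \eqref{eq:var}, telescope, and drop the term $-\dot f^{\,c}_0(s)^2$. This gives
\[
Q_c\le\sum_i\mu_i(\rho_i^2)+2\sum_i\mu_i\bigl(\rho_i\,P\dot f^{\,c}_{i+1}\bigr).
\]
Since $w_c\le d(u)$ at each tail of $c$, the first sum is at most $b_c$. For the second, fix a tail $u_0^+$ of $c$ and write
\[
\mu_i\bigl(\rho_i\,P\dot f^{\,c}_{i+1}\bigr)=z_i^c(u_0^+)\;g_i^\top\Delta_cf_{i+1}+w_c\sum_ug_i(u)\bigl(z_i^c(u^+)-z_i^c(u_0^+)\bigr)\delta_uf_{i+1}.
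\]
By \eqref{eq:basic} and \eqref{eq:point}, the first terms sum over $i$ to at most $2\sigma\sqrt{a_cb_c}$. Since $g_i(u)\le\hat x_{i,c}\,x_i(u^+)$, the second terms sum to at most $\sqrt{Z_cb_c}$. Summing over $c$ and using \eqref{eq:a} and \eqref{eq:b},
\begin{equation}\label{eq:Q}
Q\le\ell+4\sigma\ell\sqrt\Lambda+2\sqrt{\ell Z}\le5\ell\Lambda+2\sqrt{\ell Z}.
\end{equation}

\emph{Step 4: small marginals bound the oscillation.}
Fix $i$ and $c$, and abbreviate $x=x_i$ and $z=z_i^c$. On $c$, the functions $\hat x_{i,c}\,z$ and $xz$ differ by at most $\sigma\osc_c(x)$. Therefore
\[
\hat x_{i,c}^2\osc_c(z)^2\le2\osc_c(xz)^2+8\sigma^2\osc_c(x)^2 .
\]
For an edge $e=(u,v)$, the increment of the product $xz$ is
\[
x(u^+)\bigl(z(u^+)-z(v^-)\bigr)+z(v^-)\bigl(x(u^+)-x(v^-)\bigr).
\]
Applying Fact~\ref{fact:res} to $xz$, we obtain
\[
w_c\osc_c(xz)^2\le\tau\,\En(xz)\le2\tau\,\En_i(z)+2\tau\sum_{e=(u,v)}w_e\,z(v^-)^2\bigl(x(u^+)-x(v^-)\bigr)^2 .
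\]
Sum over $i$ and $c$. In the last term, first sum over $c$ using \eqref{eq:point}, and then over $i$ using Lemma~\ref{lem:energy}. With \eqref{eq:a}, this gives
\[
Z\le4\tau Q+4\tau\sigma^2\Lambda+8\sigma^2\ell\Lambda .
\]
Insert \eqref{eq:Q}, and use $8\tau\sqrt{\ell Z}\le Z/2+32\tau^2\ell$ and $\tau\le1/4$. The result is $Z\le128\,\tau\ell^2\Lambda^2$.

Finally, $c$ has at most $\ell/2$ tails, so $J_c(\dot f^{\,c})\le\ell^2Z_c/4$. By \eqref{eq:derivs}, \eqref{eq:basic}, and \eqref{eq:a},
\[
\sum_c|\partial_c^2F|\le2\ell\sum_c\sqrt{a_cZ_c}\le2\ell\sqrt{\ell\Lambda Z}\le23\sqrt{\tau\ell^5\Lambda^3}.\qedhere
\]
\end{proof}

It remains to balance the input. The sparsifier itself serves as a preconditioner for this purpose.

\begin{lemma}\label{lem:scale}
Using $O(\Lambda\log(2T))$ passes and $\Ot(n)$ memory, one can with high probability compute positive integers $\kappa(u)\le N^{O(1)}$ with the following property. Multiplying the weight of each edge leaving $u$ by $\kappa(u)$ gives a $T$-balanced graph with $d'\le e^{1/T}d$.
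\end{lemma}

\begin{proof}
For $0<\lambda\le1/2$, let $\pi_\lambda$ solve
\[
\pi_\lambda-(1-\lambda)P^\top\pi_\lambda=\mathbf1 .
\]
Then $\pi_\lambda\ge\mathbf 1$ and $\|\pi_\lambda\|_1=n/\lambda$. Suppose we know $\pi_\lambda$ to $\ell_1$ error $1/8$. Let $d_0$ be the input out-degrees, computed in one pass, and let $M=8\|d_0\|_1$. Round each coordinate of our estimate to the form $\pi(u)=\kappa(u)d_0(u)/M$ with integer $\kappa(u)$. Then $\|\pi-\pi_\lambda\|_1\le1/4$, so
\[
\pi-(1-\lambda)P^\top\pi\ge\tfrac12\mathbf1 .
\]
The graph rescaled by $\kappa$ has $d=M\pi$ and $d'=MP^\top\pi$. Thus $d'\le d/(1-\lambda)$, and all out-degrees are within a factor $O(n/\lambda)$ of each other. It suffices to reach a value $\lambda=\Theta(1/T)$ with $\lambda\le1/(2T)$.

For $\lambda=1/2$, we sum $O(\Lambda)$ terms of the Neumann series, using one pass per term. We now show how to go from $\lambda$ to $\lambda'=3\lambda/4$ in $O(\Lambda)$ passes.

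Work in the graph rescaled for $\lambda$. Put $\vartheta=1-\lambda'$, $A=D-\vartheta W$, and $S=(A+A^\top)/2$. Then $\pi_{\lambda'}=Dr$, where $A^\top r=\mathbf1$. Since $d'\le d/(1-\lambda)$,
\[
x^\top Sx=\frac\vartheta2\,\En(x)+\sum_v\Bigl(d(v)-\vartheta\,\frac{d(v)+d'(v)}2\Bigr)x(v)^2\ \ge\ \frac\vartheta2\,\En(x)+\frac\lambda8\,x^\top Dx .
\]
Run Algorithm~\ref{alg:sparsify} with $\eps=1/2$, and set $\widehat A=D-\vartheta\widehat W$. Theorem~\ref{thm:sparsify}(b) gives
\[
\|S^{-1/2}(A-\widehat A)S^{-1/2}\|\le\tfrac14 .
\]
The symmetric part of $S^{-1/2}\widehat AS^{-1/2}$ is then at least $\frac34I$, so the inverse of this matrix has norm at most $4/3$. Hence the iteration
\[
r\gets r+\widehat A^{-\top}(\mathbf1-A^\top r)
\]
reduces the error in the $S$-norm by a factor of $3$. Each iteration takes one pass.

The eigenvalues of $S$ lie between $N^{-O(1)}$ and $N^{O(1)}$, so $O(\Lambda)$ iterations suffice. Systems in the stored matrix $\widehat A$ can be solved to error $N^{-O(1)}$ by gradient descent, within the memory bound. Rounding to $O(\Lambda)$ bits does not affect convergence, because the iteration is a contraction.
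\end{proof}

We can now prove the two theorems from the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Compute the scaling of Lemma~\ref{lem:scale}, or skip this step if $G$ is Eulerian. The scaling does not change $P$. In one further pass, run Algorithm~\ref{alg:sparsify} on the rescaled graph with error $\eps/2$. Theorem~\ref{thm:sparsify} gives the memory bound and the guarantee for each fixed $s$, $t$, and $f$.

Let $Y$ be the endpoint of a $t$-step walk from $s$ on $\widehat G$. For every set $A\subseteq V$,
\[
\bigl|\Pr[Y\in A]-P^t(s,A)\bigr|\le\E\bigl|(\widehat P^t\mathbf1_A)(s)-(P^t\mathbf1_A)(s)\bigr|\le\frac\eps2+N^{-c}\le\eps .
\]
This is the first item. The second follows by a union bound over the $n^2T$ triples $(s,v,t)$. Running the walk, or computing $\widehat P^t(s,\cdot)$, requires no further passes and fits in the same memory.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:time}]
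By Fact~\ref{fact:fast}(3) and the rounding in Lemma~\ref{lem:scale}, we may assume that the graph is $T$-balanced with $d'\le e^{1/T}d$.

\emph{A fast sparsifier.}
Process the levels of Algorithm~\ref{alg:sparsify} one at a time. At each level, remove $k$ successive spanners from the lift of that level's copies. Decompose the remaining copies into short cycles by Fact~\ref{fact:fast}(2), treating pairs of parallel copies as cycles of length two. Keep the spanners and the leftover edges, and toggle the cycles.

The cycles are $(\ell,\ell^2/k)$-light for some $\ell=n^{o(1)}$, so the proof of Theorem~\ref{thm:sparsify}(a) applies. We use error $\eps/\Lambda^4$ and merge parallel copies at the end. For some $K=n^{o(1)}/\eps^2$, the procedure takes time $K$ per input edge. It returns a reweighted subgraph with the same degrees and at most $K$ edges per vertex on average.

\emph{Squaring.}
First suppose that $T$ is a power of two, and put $T_j=T/2^j$. We construct graphs $G_j$ on $V$ with at most $Kn$ edges, out-degrees $d$, and in-degrees at most $e^{1/T_j}d$. Write $P_j$ for their transition matrices. The vector $P_j^{T_j}f$ will stay close to $P^Tf$. The graph $G_0$ is the sparsified input.

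We cannot afford to form $P_j^2$ directly, because one vertex may have many incoming and many outgoing edges. Instead we represent it by a graph with edges from $V$ to a set of \emph{hubs}, and from the hubs back to $V$. Initially the hubs are a copy of $V$, and both layers are copies of $G_j$. Rescale the outgoing edges of each hub so that its in- and out-degree agree. This graph is $T_j$-balanced, since the in-degree of $v\in V$ is at most $e^{2/T_j}d(v)$.

Let $B=3K\lceil\log_2n\rceil$. Call a hub \emph{large} if it has more than $B$ incoming or more than $B$ outgoing edges. Repeat the following two operations $\lceil\log_2n\rceil$ times.
\begin{enumerate}
\item Split each large hub into four copies. Divide its incoming edges into halves $I_1,I_2$ by number, carrying fractions $\alpha_1,\alpha_2$ of their weight. Divide its outgoing edges into halves $O_1,O_2$, with fractions $\beta_1,\beta_2$. Copy $(p,q)$ receives the edges of $I_p$ with weights multiplied by $\beta_q$, and the edges of $O_q$ with weights multiplied by $\alpha_p$. Copies of degree zero are omitted.
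\item Sparsify the two-layer graph.
\end{enumerate}
The first operation changes neither the two-step transition matrix on $V$ nor the degrees in $V$. Each new hub again has equal in- and out-degree.

A graph with $n'$ vertices and at most $Kn'$ edges has at most $Kn'/B$ large hubs. Each repetition therefore multiplies the number of vertices by at most $1+3K/B$, and this number stays $O(n)$. Sparsification never adds edges to a hub, and splitting halves both of its edge counts, rounding up. So no large hub remains at the end.

We can now list all two-step paths, of which there are $O(nKB)$. Sparsifying the resulting graph on $V$ gives $G_{j+1}$. This takes time $O(nK^2B)=n^{1+o(1)}\eps^{-6}$, which dominates the cost of the repetitions.

The sparsifier needs integer weights of polynomial size. Normalize so that $\min_{v\in V}d(v)=1$. Before each call, delete hubs of degree below $N^{-C}$ and round all weights to multiples of $N^{-2C}$, for a large constant $C$. This changes the surviving degrees by a relative amount $N^{-C+O(1)}$. It changes the rows of the transition matrix on $V$ by the same amount in $\ell_1$ norm. Such errors are negligible over $T$ steps, and they are absorbed by the slack in the definition of a balanced graph.

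Apply Theorem~\ref{thm:sparsify}(a) to each of the $O(\Lambda^2)$ calls, with the relevant horizon and with $f$ extended by zero to the hubs. Take a union bound over starting vertices. With high probability, the final matrix $M=P_{\log_2T}$ satisfies
\[
\|Mf-P^Tf\|_\infty=O(\eps/\Lambda^2).
\]

\emph{General $T$.}
Write $T=t_1+\dots+t_r$ as a sum of distinct powers of two, and construct $M_i$ for $P^{t_i}$ as above. Then
\[
M_1\cdots M_rf-P^Tf=\sum_{i=1}^rM_1\cdots M_{i-1}\,(M_i-P^{t_i})\,P^{t_{i+1}+\dots+t_r}f .
\]
Each test function $P^{t_{i+1}+\dots+t_r}f$ is deterministic and bounded by one. Stochastic matrices do not increase the $\ell_\infty$ norm. The total error is therefore at most $\eps/2$ with high probability, which proves the first item.

To sample, start at $s$ and take one step of each of $M_1,\dots,M_r$ in turn. The total variation bound follows as in the proof of Theorem~\ref{thm:main}.
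\end{proof}

\begin{remark}[Dependence on the error]\label{rem:eps}
The memory bound for estimating $P^T(s,v)$ cannot be made polylogarithmic in $1/\eps$. Let Alice and Bob hold sets $\mathcal A,\mathcal B\subseteq[q]^2$. Build a graph with $O(q)$ vertices as follows.
\begin{itemize}
\item The walk starts on a directed path, and leaves it for vertex $a_i$ at time $i$ with probability $1/q$, for each $i\in[q]$.
\item Alice adds $a_i\to b_j$ for $(i,j)\in\mathcal A$, and Bob adds $b_j\to c_i$ for $(i,j)\in\mathcal B$.
\item There is a path $c_1\to\dots\to c_q$. The vertex $c_q$ and all $a_i$ and $b_j$ have an edge to an absorbing vertex.
\end{itemize}
The probability of being at $c_q$ at time $q+2$ is zero if the sets are disjoint, and at least $1/(q(q+1)^2)$ otherwise. Set disjointness on $q^2$ elements needs $\Omega(q^2)$ bits of communication \cite{KS}. So for some $\eps=\Theta(n^{-3})$, every $p$-pass algorithm needs $\Omega(n^2/p)$ bits of memory.
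\end{remark}

\end{document}
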